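\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{{\sf d}}
\newcommand{\mm}{{\sf m}}
\newcommand{\KK}{{\sf K}_{\rm opt}}
\newcommand{\CC}{{\sf C}}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\step}[1]{\smallskip{\it\underline{#1}.}}

\title{Sharp Sobolev inequalities versus rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sobolev inequality, Hardy inequality, sharp constant, volume growth, rectifiability.}

\begin{document}

\begin{abstract}
We show that a Sobolev constant close to the Euclidean one constrains the fine structure of a metric measure space, with no curvature, doubling or Poincar\'e assumption. If a complete metric space with its Hausdorff measure $\HH^N$ supports the Sobolev inequality with an almost Euclidean constant, then the real number $N$ is an integer. If the space is also infinitesimally Hilbertian, it is $N$-rectifiable. We obtain as well a form of Ledoux's rigidity theorem in which a bound on the volume of balls replaces the Ricci bound. Finally, we prove an intrinsic counterpart of Allard's rectifiability theorem for spaces supporting the sharp Hardy inequality.
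\end{abstract}
\maketitle

\section{Introduction and Main results}

Ledoux \cite{L99} proved that a complete $n$-manifold with non-negative Ricci curvature which supports the Sobolev inequality with the Euclidean constant is isometric to $\R^n$. Many related results are known for Riemannian, Finsler and non-smooth spaces under curvature or Bishop--Gromov assumptions, see e.g.\ \cite{BK,K26,KO}. Ledoux \cite{L00} also asked what the sharp inequality implies \emph{by itself}, and conjectured that balls have at least Euclidean volume. Asymptotic forms of this statement were proved by Carron \cite{C20} on manifolds and by Krist\'aly \cite{K25} on metric measure spaces.

To recall the latter, fix real numbers $1<p<N$ and put
\[
p^\star=\frac{pN}{N-p},\qquad p'=\frac p{p-1},\qquad \kappa=\frac{N-p}{p},\qquad \omega_N=\frac{\pi^{N/2}}{\Gamma(N/2+1)}.
\]
Let $\mm_N=N\omega_Ns^{N-1}{\rm d}s$ on $\R_+$. Let $\KK$ be the best constant in $\|f\|_{L^{p^\star}(\mm_N)}\le\KK\|f'\|_{L^p(\mm_N)}$. By Bliss \cite{Bl} it is attained by $(\lambda+s^{p'})^{-\kappa}$, $\lambda>0$; for integer $N$ it is the Aubin--Talenti constant. Suppose that a metric measure space $(X,\dd,\mm)$ supports
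\begin{equation}\label{Sob}
\|u\|_{L^{p^\star}(X,\mm)}\le \CC\,\||\nabla u|\|_{L^p(X,\mm)}
\end{equation}
for all boundedly supported Lipschitz functions $u$. Then, by \cite[Theorem 1.1, Remark 3.1]{K25},
\begin{equation}\label{vol}
\lim\frac{\mm(B_r(x))}{\omega_Nr^N}\ge\Big(\frac{\KK}{\CC}\Big)^N
\end{equation}
both for $r\to\infty$ and for $r\to0$, whenever the limit exists.

Our purpose is to describe the spaces for which \eqref{vol} is nearly an equality, again with no curvature assumption. At a single point nothing can be said about $N$, since the cone $(\R_+,|\cdot|,\mm_N)$ gives equality at its tip for every real $N$. On a set of positive measure the situation is very different.

Below, $|\nabla u|$ may be the minimal $p$-weak upper gradient, or any gradient in the sense of \S\ref{s21}. We call it \emph{Hilbertian} if it obeys the parallelogram law. For the minimal $2$-weak upper gradient this is infinitesimal Hilbertianity, which holds for instance on sub-Riemannian manifolds.

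\begin{theorem}\label{T1} {\rm (Integer dimension and rectifiability)} There is $\varepsilon=\varepsilon(N,p)>0$ with the following property. Let $(X,\dd,\mm)$ support \eqref{Sob}, and assume that
\[
E=\Big\{x\in X:\ \limsup_{r\to0}\frac{\mm(B_r(x))}{\omega_Nr^N}\le(1+\varepsilon)\Big(\frac{\KK}{\CC}\Big)^N\Big\}
\]
has positive measure. Then:
\begin{enumerate}
\item[(i)] $N$ is an integer;
\item[(ii)] if the gradient is Hilbertian, $E$ is $N$-rectifiable.
\end{enumerate}
\end{theorem}

The Hausdorff measure has upper density at most one almost everywhere. For this measure, therefore, the Sobolev inequality is the only hypothesis left.

\begin{corollary}\label{cor} If $(X,\dd,\HH^N)$ is a metric measure space supporting \eqref{Sob} with $\CC\le(1+\varepsilon)^{1/N}\KK$, then $N$ is an integer. If the gradient is Hilbertian, then $X$ is $N$-rectifiable.
\end{corollary}

In Euclidean space, the existence of a positive and finite density implies integer dimension and rectifiability, by Marstrand \cite{Ma} and Preiss \cite{Pr}. In metric spaces this fails, as snowflakes and Heisenberg groups show. A counterexample has been announced by Bate \cite{B26} even for Hausdorff density one. Theorem \ref{T1} shows that an almost sharp Sobolev inequality restores these conclusions, and the density need not exist.

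Our second result is the global version.

\begin{theorem}\label{T2} {\rm (Rigidity without curvature)} Let $(X,\dd,\mm)$ support \eqref{Sob} with $\CC=\KK$, and assume that $\mm(B_r(x))\le\omega_Nr^N$ for all $x\in X$ and $r>0$. Then equality holds for every ball, $N$ is an integer, $X$ is geodesic and $N$-rectifiable, and $\mm=\HH^N$. If the gradient is Hilbertian, $X$ is isometric to $\R^N$.
\end{theorem}

The last section of \cite{K25} singles out the Hardy inequality
\begin{equation}\label{Har}
\kappa^p\int_X\frac{|u|^p}{\dd(z,\cdot)^p}\,{\rm d}\mm\le\int_X|\nabla u|^p\,{\rm d}\mm
\end{equation}
as a borderline case in which the analogue of \eqref{vol} degenerates. Indeed, \eqref{Har} is unchanged when $\mm$ is multiplied by a constant. Inequalities of this type have been related to curvature and to volume comparison in \cite{HX,K18,XZ}. We show that \eqref{Har} gives the conclusions of Theorem \ref{T1} with no upper bound on the density at all.

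\begin{theorem}\label{T3} {\rm (Sharp Hardy inequality)} Assume that \eqref{Har} holds for every $z\in X$ and every boundedly supported Lipschitz function $u$. Then:
\begin{enumerate}
\item[(i)] the density $\Theta(x)=\lim_{r\to0}\mm(B_r(x))/(\omega_Nr^N)$ exists and is finite at every point;
\item[(ii)] if $\{\Theta>0\}$ has positive measure, $N$ is an integer; if in addition the gradient is Hilbertian, this set is $N$-rectifiable;
\item[(iii)] if the gradient is Hilbertian and $ar^N\le\mm(B_r(x))\le br^N$ for some $a,b>0$ and all $x,r$, then $X$ is uniformly rectifiable.
\end{enumerate}
\end{theorem}

Minimal submanifolds satisfy the sharp Hardy inequality, see Carron \cite{C97} for $p=2$. Thus Theorem \ref{T3} may be viewed as an intrinsic form of Allard's rectifiability theorem \cite{Al}, in which \eqref{Har} replaces both stationarity and the ambient space.

The proofs go by blow-up. In the limit, radial functions about \emph{every} point are extremal. Their first variation, an idea going back to Bakry and Ledoux \cite{BL}, transports the measure along rays. This forces integer dimension. That step is close to the work of Magnabosco, Mondino and Rossi \cite{MMR} and of Li \cite{Li} on the measure contraction property, and we claim no novelty for it in isolation. In the Hilbertian case the Gaussian satisfies the semigroup identity, so the limit is Euclidean; compare the heat kernel rigidity of Carron and Tewodrose \cite{CT}. We return from the limits to $X$ by Bate's method \cite{B20,B22}. We do not settle Ledoux's conjecture on individual balls, and our $\varepsilon$ is not explicit.

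Section \ref{S2} fixes notation. Section \ref{S3} studies the limit spaces, and Section \ref{S4} contains a rectifiability criterion. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S5}, and Theorem \ref{T3} in Section \ref{S6}. Examples and open points are collected in Section \ref{S7}.

\section{Preliminaries}\label{S2}

\subsection{Metric measure spaces \& gradients}\label{s21}
Throughout, $(X,\dd)$ is complete and separable, and $\mm$ is a Borel measure of full support which is finite on bounded sets. Balls are open, and $\rho_x=\dd(x,\cdot)$. We normalize $\HH^N$ by the gauge $\omega_N({\rm diam}/2)^N$. A set is \emph{$n$-rectifiable} if it is covered, up to an $\HH^n$-null set, by countably many Lipschitz images of subsets of $\R^n$. For Lipschitz $u$ let
\[
\lip u(x)=\limsup_{y\to x}\frac{|u(y)-u(x)|}{\dd(x,y)},\qquad \lip_au(x)=\inf_{r>0}{\rm Lip}(u|_{B_r(x)}).
\]

A \emph{gradient} assigns to each Lipschitz $u$ a non-negative $|\nabla u|\in L^\infty(\mm)$ such that, almost everywhere,
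\[
|\nabla(u+v)|\le|\nabla u|+|\nabla v|,\qquad|\nabla(\lambda u)|=|\lambda||\nabla u|,\qquad|\nabla u|\le\lip_au .
\]
It is \emph{Hilbertian} if $|\nabla(u+v)|^2+|\nabla(u-v)|^2=2|\nabla u|^2+2|\nabla v|^2$ almost everywhere.

Let $f,g$ be $1$-Lipschitz, and let $\Phi$ be $C^1$ with $\Phi(f,g)$ Lipschitz. Denote its partial derivatives, evaluated at $(f,g)$, by $\Phi_1,\Phi_2$. Then
\begin{equation}\label{ch1}
|\nabla\Phi(f,g)|\le|\Phi_1|+|\Phi_2|.
\end{equation}
In the Hilbertian case there is a function $\Gamma(f,g)=\Gamma(g,f)$ with values in $[-1,1]$ such that
\begin{equation}\label{ch2}
|\nabla\Phi(f,g)|^2\le\Phi_1^2+2\Gamma(f,g)\Phi_1\Phi_2+\Phi_2^2 .
\end{equation}
Indeed, at almost every point $|\nabla(\alpha f+\beta g)|^2$ is a quadratic form in $(\alpha,\beta)\in\mathbb Q^2$. Moreover, $|\nabla(\alpha f+\beta g)|$ differs from $|\nabla\Phi(f,g)|$ by at most $|\Phi_1-\alpha|+|\Phi_2-\beta|$.

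We use the density theorems of \cite[2.10.19]{Fe}. If $F$ is a Borel set and $ar^N\le\mm(B_r(x))\le br^N$ for all $x\in F$ and $r\le r_0$, then $\mm$ and $\HH^N$ are comparable on $F$, and
\begin{equation}\label{dens}
\mm(B_r(x)\setminus F)=o(r^N)\quad\text{as }r\to0,\ \text{ for a.e. }x\in F.
\end{equation}

\subsection{Convergence \& flatness}
Consider spaces $(X_j,\dd_j,\mm_j)$, closed sets $F_j\subset X_j$ and points $o_j\in F_j$. We call the sequence \emph{$(a,b)$-regular}, where $0<a\le b<\infty$, if for all $R,r>0$:
\begin{itemize}
\item $\mm_j(B_R(o_j)\setminus F_j)\to0$;
\item $a-o(1)\le\mm_j(B_r(x))/(\omega_Nr^N)\le b+o(1)$, uniformly for $x\in F_j\cap B_R(o_j)$.
\end{itemize}
By Gromov's compactness theorem, a subsequence of $(F_j,\dd_j,\mm_j|_{F_j},o_j)$ converges in the pointed measured Gromov--Hausdorff sense. The limit $(Y,\dd,\mu)$ is proper, and all its balls satisfy $a\le\mu(B_r(y))/(\omega_Nr^N)\le b$.

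By McShane's extension theorem, every $1$-Lipschitz $g$ on $Y$ is a limit, uniformly on bounded parts of $F_j$, of $1$-Lipschitz functions $g_j$ on $X_j$. If $F_j\ni x_j\to x$, and $\Psi(s,t)$ is continuous and vanishes for large $s$, then
\begin{equation}\label{conv}
\int_{X_j}\Psi(\rho_{x_j},g_j)\,{\rm d}\mm_j\to\int_Y\Psi(\rho_x,g)\,{\rm d}\mu .
\end{equation}

Given $n\in\mathbb N$, a set $F$ is \emph{$\delta$-flat at $(x,r)$} if there is a map $\pi:F\cap B_r(x)\to\R^n$ with $\pi(x)=0$ which changes distances by at most $\delta r$, and whose image comes within $\delta r$ of every point of $\{|\xi|<r\}$.

\subsection{Quoted results}
\begin{enumerate}
\item[(A)] (Cheeger \cite{Ch}, Keith \cite{Ke}.) Let $(Y,\dd,\mu)$ be complete and doubling, and let it support a $(1,1)$-Poincar\'e inequality for the pairs $(f,\lip f)$ with $f$ Lipschitz. Then $Y$ is covered, up to a null set, by countably many charts $(A,\phi)$, where $A$ is Borel and $\phi:Y\to\R^k$ is Lipschitz. At a.e.\ $x\in A$ the function $\xi\mapsto\lip(\xi\cdot\phi)(x)$ is a norm. Each Lipschitz $f$ satisfies, at a.e.\ $x\in A$,
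\[
f(y)=f(x)+Df(x)\cdot(\phi(y)-\phi(x))+o(\dd(x,y)).
\]
Moreover $\phi_\#(\mu|_A)\ll\mathcal L^k$, by De Philippis, Marchese and Rindler \cite{DMR}.
\item[(B)] (Bate \cite[Theorem 1.1]{B20}.) Let $G$ be a purely $n$-unrectifiable subset of a complete metric space, with $\HH^n(G)<\infty$ and positive lower $n$-density almost everywhere. Then the maps $f$ with $\HH^n(f(G))=0$ are dense, in the supremum norm, among bounded $1$-Lipschitz maps into $\R^n$.
\item[(C)] (Bate, Hyde and Schul \cite[Theorem A]{BHS}.) An Ahlfors $n$-regular metric space is uniformly rectifiable, i.e., has big pieces of Lipschitz images of subsets of $\R^n$, provided that for each $\delta>0$ the pairs $(x,r)$ at which it is not $\delta$-flat form a Carleson set.
\item[(D)] (Schoenberg \cite{Sc}.) A separable metric space embeds isometrically into a Hilbert space if $e^{-\lambda\dd^2}$ is a positive definite kernel for every $\lambda>0$.
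\end{enumerate}

\section{The limit spaces}\label{S3}

In this section $(Y,\dd,\mu)$ is the limit of a regular sequence, and
\begin{equation}\label{unif}
\mu(B_r(y))=\omega_Nr^N\qquad\text{for all }y\in Y,\ r>0.
\end{equation}
We assume either that all $X_j$ support \eqref{Sob} with $\CC=\KK$, or that all of them support \eqref{Har} at every pole. We speak of the \emph{Hilbertian case} if all their gradients are Hilbertian. A \emph{test function} is a $C^1$ function $\psi(s,t)$ which vanishes for $s$ outside a compact subset of $(0,\infty)$.

\begin{proposition}\label{P1} For every $x\in Y$, every $1$-Lipschitz $g$ and every test function $\psi$,
\begin{equation}\label{var1}
\int_Y\Big(\psi_1+\frac{N-1}{s}\psi\Big)(\rho_x,g)\,{\rm d}\mu\le\int_Y|\psi_2|(\rho_x,g)\,{\rm d}\mu .
\end{equation}
In the Hilbertian case, for all $x,y\in Y$ there is a function $c:Y\to[-1,1]$ such that, for every test function,
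\begin{equation}\label{var2}
\int_Y\Big[\Big(\psi_1+\frac{N-1}{s}\psi\Big)(\rho_x,\rho_y)+c\,\psi_2(\rho_x,\rho_y)\Big]{\rm d}\mu=0 .
\end{equation}
The identity with $x$ and $y$ interchanged holds with the same $c$.
\end{proposition}

\begin{proof}
By \eqref{unif}, $\rho_x$ pushes $\mu$ forward to $\mm_N$. Radial integrals on $Y$ are therefore those of the model cone.

\step{Step 1: extremal profiles} In the Sobolev case let $U=(1+s^{p'})^{-\kappa}$ and $U_k(s)=U(s)\eta(s/k)$. In the Hardy case let $U=s^{-\kappa}$ and $U_k(s)=U(s)\eta(k^{-1}\log s)$. Here $\eta\in C_c^1(\R)$ is non-negative and equals $1$ near $0$.

In the first case, $U_k\to U$ in $L^{p^\star}(\mm_N)$ and $U_k'\to U'$ in $L^p(\mm_N)$. In the second case, the deficit of $U_k$ in \eqref{Har} on the model cone is
\[
N\omega_N\,k\int_\R\big(|k^{-1}\eta'-\kappa\eta|^p-\kappa^p\eta^p\big)\ \longrightarrow\ -N\omega_Np\kappa^{p-1}\int_\R\eta^{p-1}\eta'=0.
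\]
In both cases $U'<0$. Put $w=|U'|^{p-1}$. The Euler--Lagrange equation of $U$ reads
\begin{equation}\label{EL}
s^{1-N}(s^{N-1}w)'=\KK^{-p}\|U\|_{L^{p^\star}(\mm_N)}^{p-p^\star}U^{p^\star-1},\quad\text{respectively}\quad s^{1-N}(s^{N-1}w)'=\kappa^ps^{-p}U^{p-1}.
\end{equation}

\step{Step 2: first variation} Let $\varphi=\psi/w$. Take $k$ so large that $U_k=U$ on a compact interval $I\subset(0,\infty)$ outside which $\varphi$ vanishes. For small $\tau>0$ put
\[
u_j=U_k(\rho_{x_j})+\tau\varphi(\rho_{x_j},g_j).
\]
Since $|U'|$ is bounded below on $I$, \eqref{ch1} gives
\[
|\nabla u_j|^p\le|U_k'|^p+p\tau w\,(\Lambda_j-\varphi_1)+C\tau^2\mathbf 1_{\{\rho_{x_j}\in I\}},\qquad\Lambda_j=|\varphi_2|,
\]
with $C$ independent of $j,k,\tau$.

In the Hilbertian case take $g_j=\rho_{y_j}$ with $F_j\ni y_j\to y$. By \eqref{ch2}, the same bound holds with $\Lambda_j=-\Gamma(\rho_{x_j},\rho_{y_j})\varphi_2$. Along a subsequence, the measures $\Gamma(\rho_{x_j},\rho_{y_j})\mm_j|_{F_j}$ converge weakly to $c\mu$ with $|c|\le1$. This $c$ is unchanged when $x$ and $y$ are interchanged.

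Insert $u_j$ into \eqref{Sob} or \eqref{Har}. Let $j\to\infty$, using \eqref{conv}, and then let $k\to\infty$. By Step 1 the terms of order zero in $\tau$ cancel. Dividing by $\tau$, letting $\tau\to0$ and using \eqref{EL}, we get
\[
\int_Ys^{1-N}(s^{N-1}w)'\varphi\,{\rm d}\mu\le\int_Yw(\Lambda-\varphi_1)\,{\rm d}\mu,
\]
where $\Lambda=|\varphi_2|$, respectively $\Lambda=-c\varphi_2$. Since $\psi=w\varphi$, the first choice gives \eqref{var1}. The second, applied to $\pm\psi$, gives \eqref{var2}.
\end{proof}

\begin{proposition}\label{P2} The number $N$ is an integer, $Y$ is geodesic and $N$-rectifiable, and $\mu=\HH^N$. In the Hilbertian case $Y$ is isometric to $\R^N$.
\end{proposition}

\begin{proof}
\step{Step 1: transport along rays} Fix $x\in Y$. Let $\nu_i=f_i(\rho_x)\mu$, $i=0,1$, be boundedly supported probability measures such that
\[
W(s):=\nu_0(B_s(x))-\nu_1(B_s(x))\ge0\qquad\text{for all }s>0 .
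\]
We claim that they have a coupling concentrated on
\begin{equation}\label{ray}
\{(y,z):\ \dd(x,y)+\dd(y,z)=\dd(x,z)\}.
\end{equation}
Suppose first that $f_i\in C_c^\infty(0,\infty)$. Then \eqref{var1} with $\psi=tW(s)/(N\omega_Ns^{N-1})$ gives
\[
\int g\,{\rm d}(\nu_0-\nu_1)\le\int_0^\infty W\,{\rm d}s=\int\rho_x\,{\rm d}(\nu_1-\nu_0)
\]
for every $1$-Lipschitz $g$. For general $f_i$ the same inequality follows by convolving both radial distributions with one mollifier supported in $(0,\infty)$. By Kantorovich duality there is a coupling under which the mean of $\dd(y,z)$ is at most the mean of $\rho_x(z)-\rho_x(y)$. The triangle inequality then proves the claim.

Apply the claim to two thin annuli, and let their width tend to zero. Since $Y$ is proper and $\mu$ has full support, we obtain:
\begin{itemize}
\item[$(*)$] for $y\ne x$ and $s>0$ there is $z$ with $\dd(x,z)=s$ and $\dd(y,z)=|s-\dd(x,y)|$.
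\end{itemize}
In particular $Y$ is geodesic.

\step{Step 2: Poincar\'e inequality} Let $f$ be Lipschitz and $h>0$. Put
\[
L_hf(y)=\sup_{0<\dd(y,z)\le2h}\frac{|f(z)-f(y)|}{\dd(y,z)} .
\]
Let $\nu_i$ be the normalized restriction of $\mu$ to $A_i=\{ih\le\rho_x<(i+1)h\}$. The coupling of $\nu_i$ and $\nu_{i+1}$ from Step 1 moves points by at most $2h$. Hence
\[
\int|f-f(x)|\,{\rm d}\nu_k\le h\,{\rm Lip}(f)+2h\sum_{i<k}\int L_hf\,{\rm d}\nu_i .
\]
On $A_i$ we have $\mu(A_i)\ge\omega_Nh\rho_x^{N-1}$. Take $h=r/l$, average over $k<l$ with weights $\mu(A_k)$, and let $l\to\infty$. This gives
\[
\frac1{\mu(B_r(x))}\int_{B_r(x)}|f-f(x)|\,{\rm d}\mu\le\frac2{\omega_N}\int_{B_r(x)}\rho_x^{1-N}\lip f\,{\rm d}\mu .
\]
Integrating over $x$ in a ball of radius $r/2$ yields a $(1,1)$-Poincar\'e inequality. Thus (A) applies.

\step{Step 3: charts are piecewise bi-Lipschitz} Let $(A,\phi)$ be a chart with values in $\R^k$ and $\mu(A)>0$. After a countable decomposition, we may assume that $|\xi|\le L\lip(\xi\cdot\phi)(x)$ for all $x\in A$ and $\xi\in\R^k$. Then $|Df|\le L$ a.e.\ on $A$ for every $1$-Lipschitz $f$.

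For $x\in A$, let $Z_r$ be the set of $z\in B_1(x)$ such that
\[
|\rho_z(y)-\rho_z(x)|\le L|\phi(y)-\phi(x)|+\tfrac12\dd(x,y)\qquad\text{for all }y\in B_r(x).
\]
Each $\rho_z$ is differentiable almost everywhere. By Fubini's theorem, for a.e.\ $x\in A$ we therefore have $\mu(Z_r)\to\mu(B_1(x))$ as $r\to0$. Fix such an $x$.

Couple the normalized restrictions of $\mu$ to $B_r(x)$ and $B_1(x)$ as in Step 1. If $(y,z)$ belongs to \eqref{ray}, then $\rho_z(x)-\rho_z(y)=\dd(x,y)$. If moreover $z\in Z_r$, then
\[
\dd(x,y)\le2L|\phi(y)-\phi(x)| .
\]
So this inequality holds on a proportion $1-o(1)$ of $B_r(x)$. By \eqref{unif}, every point of $B_{r/2}(x)$ lies within $o(r)$ of a point where it holds. Since $\phi$ is Lipschitz,
\[
\liminf_{y\to x}\frac{|\phi(y)-\phi(x)|}{\dd(x,y)}\ge\frac1{2L}.
\]
Consequently, up to a null set, $A$ is a countable union of Borel sets on which $\phi$ is bi-Lipschitz.

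A piece of positive measure has Hausdorff dimension $N$ by \eqref{unif}. Its image has positive $\mathcal L^k$-measure by (A). Hence $N=k$, and $Y$ is $N$-rectifiable. By Kirchheim \cite{Ki}, $\HH^N$ has density one almost everywhere, so $\mu=\HH^N$.

\step{Step 4: the Hilbertian case} The function $P_t(s)=(4\pi t)^{-N/2}e^{-s^2/4t}$ satisfies
\[
\partial_tP=P''+\frac{N-1}sP',\qquad\int_YP_t(\rho_x)\,{\rm d}\mu=1 .
\]
Fix $x,y\in Y$ and $0<t<T$. By a cut-off argument based on \eqref{unif}, identity \eqref{var2} holds for $\psi(s,s')=P_t'(s)P_{T-t}(s')$. Together with its symmetric counterpart it gives
\[
\int(\partial_tP)_t(\rho_x)P_{T-t}(\rho_y)\,{\rm d}\mu=-\int c\,P_t'(\rho_x)P'_{T-t}(\rho_y)\,{\rm d}\mu=\int P_t(\rho_x)(\partial_tP)_{T-t}(\rho_y)\,{\rm d}\mu .
\]
Thus $\int P_t(\rho_x)P_{T-t}(\rho_y)\,{\rm d}\mu$ is independent of $t$. Comparing $t\to0$ with $t=T/2$, we find
\[
P_T(\dd(x,y))=\int_YP_{T/2}(\rho_x)P_{T/2}(\rho_y)\,{\rm d}\mu .
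\]
The right-hand side is a positive definite kernel. By (D), we may regard $Y$ as a subset of a Hilbert space. By $(*)$, it contains the line through any two of its points. So $Y$ is an affine subspace, and its dimension is $N$.
\end{proof}

\section{A rectifiability criterion}\label{S4}

The next statement is a variant of Bate's criterion \cite{B22} with a fixed flatness parameter, and the strategy is his. For Euclidean models the required surface can be built by barycentric subdivision, so we give the proof.

\begin{proposition}\label{P3} For each $n\in\mathbb N$ there is $\delta(n)>0$ with the following property. Let $F\subset X$ be compact, with $ar^n\le\mm(B_r(x))\le br^n$ for $x\in F$ and $r\le r_0$. Suppose that, for a.e.\ $x\in F$, the set $F$ is $\delta(n)$-flat at $(x,r)$ for all small $r$. Then $F$ is $n$-rectifiable.
\end{proposition}

\begin{proof}
Below, $C$ denotes constants depending only on $n$. We choose first $s=s(n)$ small, and then $\delta=10\delta(n)$ small in terms of $s$.

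\step{Step 1: a map with null image} Suppose that $F$ is not rectifiable. Flatness at all scales below a given one passes to the closure of a set of centres, if the parameter is multiplied by $10$ and the scale is halved. So there is a compact purely unrectifiable set $G\subset F$ with $\mm(G)>0$, at whose points $F$ is $\delta$-flat at all scales below some $r_1>0$. By \eqref{dens}, $G$ has positive lower density almost everywhere.

Fix $x\in G$ with $\mm(B_r(x)\setminus G)=o(r^n)$. Rescale $\dd$ and $\mm$ by $r^{-1}$ and $r^{-n}$, with $r$ small. We may thus assume that $r_0,r_1\ge1$ and that $\mm(B_1(x)\setminus G)$ is as small as we wish.

Let $\pi$ be a flatness map at $(x,1)$. The functions $\inf_z\{\pi^i(z)+\rho_z\}$ are $1$-Lipschitz and lie within $\delta$ of the coordinates $\pi^i$. By (B), there is a $\sqrt n$-Lipschitz map $f:F\to\R^n$ such that
\[
|f-\pi|\le C\delta\ \text{ on }F\cap B_1(x),\qquad\mathcal L^n(f(G))=0 .
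\]

\step{Step 2: subdivision} Let $Q=[-\ell,\ell]^n$ with $\ell=1/(4\sqrt n)$. Let $T_0$ be a triangulation of $Q$ with mesh at most $s/2$, and let $T_l$ be its $l$-th barycentric subdivision. Put $s_l=s\big(\frac{2n+1}{2n+2}\big)^l$. We define inductively a map $\iota$ from the vertices of the $T_l$ into $F$. For a simplex $\sigma$, let $\iota(\sigma)$ be the image of its vertex set.

For a vertex $v$ of $T_0$, choose $\iota(v)$ with $|\pi(\iota(v))-v|\le\delta$. Call an $n$-simplex $\sigma$ of $T_l$ \emph{eligible} if $l=0$ or its parent is active. Call it \emph{active} if it is eligible and ${\rm dist}(\iota(\sigma),G)\le s_l$. Now let $\sigma'$ be a face of $T_l$ with barycentre $v'$.
\begin{itemize}
\item If $\sigma'$ belongs to an active simplex, let $\iota(v')$ minimize $\sum_{v}\dd(\cdot,\iota(v))^2$ over $F$, the sum being over the vertices of $\sigma'$.
\item Otherwise, let $\iota(v')$ be any point of $\iota(\sigma')$.
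\end{itemize}

We claim that every eligible $\sigma\in T_l$ satisfies ${\rm diam}\,\iota(\sigma)\le s_l$. This is clear for $l=0$. Let $\sigma\in T_l$ be active and satisfy the claim. The minimizer attached to a face of $\sigma$ lies within $\sqrt n\,s_l$ of the images of the vertices of that face. So all these points lie in a ball of radius $(\sqrt n+3)s_l$ centred on $G$. Let $\pi'$ be a flatness map for that ball.

For $k$ points $\xi_v\in\R^n$ with barycentre $\bar\xi$ one has
\[
\sum_v|\xi-\xi_v|^2=\sum_v|\bar\xi-\xi_v|^2+k|\xi-\bar\xi|^2 .
\]
Take $\xi_v=\pi'(\iota(v))$, and compare the minimizer with a point of $F$ whose image is within $C\delta s_l$ of $\bar\xi$. This gives $|\pi'(\iota(v'))-\bar\xi|\le C\sqrt\delta\,s_l$. Euclidean barycentric subdivision reduces diameters by the factor $n/(n+1)$. Hence the children of $\sigma$ have images of diameter at most $(\frac n{n+1}+C\sqrt\delta)s_l\le s_{l+1}$, which proves the claim.

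In either case of the construction, $\iota(v')$ lies within $\sqrt n\,s_l$ of $\iota(\sigma')$. Summing a geometric series, we obtain
\begin{equation}\label{drift}
{\rm dist}(\iota(v),\iota(\sigma))\le Cs_l\quad\text{for all }\sigma\in T_l\text{ and all later vertices }v\in\sigma .
\end{equation}
In particular, $\iota$ takes values in $B_{1/2}(x)$.

\step{Step 3: covering} Let $h_l:Q\to\R^n$ be affine on the simplices of $T_l$ and equal to $f\circ\iota$ at the vertices. By \eqref{drift},
\[
|h_l(q)-q|\le C(s+\delta)\le\ell/2\qquad\text{for all }q\in Q .
\]
Brouwer's theorem gives $h_l(Q)\supset\frac12Q$.

Every $q\in Q$ lies either in an active simplex of $T_l$, or in an eligible but inactive simplex of some $T_i$ with $i\le l$. In the first case, $h_l(q)$ is within $Cs_l$ of $f(G)$. In the second case, \eqref{drift} shows that it is within $Cs_i$ of $f(z)$, where $z\in F\cap B_{1/2}(x)$ and $B_{s_i}(z)\cap G=\emptyset$.

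Since $f(G)$ is compact and $s_l\to0$, the set $\frac12Q\setminus f(G)$ is covered by balls of the second kind. Apply the $5r$-covering lemma to the corresponding balls $B_{s_i}(z)$ in $X$. We obtain disjoint balls $B_{t_k}(z_k)\subset B_1(x)\setminus G$, with $z_k\in F$, such that the balls of radius $Ct_k$ about $f(z_k)$ still cover $\frac12Q\setminus f(G)$. Therefore
\[
\ell^n\le C\sum_kt_k^n\le Ca^{-1}\mm(B_1(x)\setminus G),
\]
which contradicts Step 1.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S5}

Multiplying $\mm$ by $\lambda$ replaces $\CC$ by $\lambda^{-1/N}\CC$. So we may assume that $\CC=\KK$.

\step{Step 1: non-collapsing} There is $a=a(N,p)\in(0,1]$ such that $\mm(B_r(x))\ge a\omega_Nr^N$ for every ball. To see this, let $r_j=(1+2^{-j})r/2$ and $v_j=r^{-N}\mm(B_{r_j}(x))$. Cut-off functions in \eqref{Sob} give
\[
v_{j+1}\le(2^{j+3}\KK)^{p^\star}v_j^{p^\star/p}.
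\]
If $v_0$ were below a constant depending only on $N$ and $p$, then $v_j\to0$. This is impossible because $\mm(B_{r/2}(x))>0$.

\step{Step 2: volumes in the limit} Let $Y$ be the limit of an $(a,1)$-regular sequence of spaces supporting \eqref{Sob}. We prove \eqref{unif} by a form of Ledoux's argument \cite{L99}.

Fix $x\in Y$. By \eqref{conv},
\[
\|f(\rho_x)\|_{L^{p^\star}(\mu)}\le\KK\|f'(\rho_x)\|_{L^p(\mu)}\qquad\text{for }f\in C_c^1([0,\infty)).
\]
By truncation and the upper volume bound, this also holds for $f=(\lambda+s^{p'})^{-\kappa}$. Put
\[
G(\lambda)=\int_Y(\lambda+\rho_x^{p'})^{1-N}{\rm d}\mu,\qquad\beta=\frac p{p^\star}<1 .
\]
The inequality becomes
\begin{equation}\label{ode}
\Big(\frac{-G'}{N-1}\Big)^\beta\le(\KK\kappa p')^p\Big(G+\frac{\lambda G'}{N-1}\Big).
\end{equation}
The corresponding function $G_0$ of the model cone is a multiple of $\lambda^{-\kappa}$, and it gives equality in \eqref{ode}.

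Let $h=G/G_0$ and $\tau=G'/G_0'$. Both take values in $[a,1]$, by the volume bounds and the layer cake formula. With $\gamma=\kappa/(N-1)\in(0,1)$, inequality \eqref{ode} reads $(1-\gamma)\tau^\beta\le h-\gamma\tau$. Hence
\[
\lambda h'=\kappa(h-\tau)\ge\kappa(1-\gamma)(\tau^\beta-\tau)\ge0 .
\]
So $h$ has a limit $h_0\ge a$ as $\lambda\to0$, and $\lambda h'\to0$ along some sequence $\lambda\to0$. Along that sequence $\tau\to h_0$, and therefore $h_0^\beta=h_0$. Thus $h_0=1$ and $h\equiv1$. Since $\mu(B_r(x))\le\omega_Nr^N$ for every $r$, the identity $G=G_0$ forces \eqref{unif}.

Theorem \ref{T2} now follows from Proposition \ref{P2}, applied to the constant sequence $F_j=X_j=X$.

\step{Step 3: almost rigidity} For each $\delta>0$ there is $\eta=\eta(N,p,\delta)>0$ with the following property. Let $F\subset X$ be closed, $x\in F$ and $r>0$. Suppose that $\mm(B_{r/\eta}(x)\setminus F)\le\eta r^N$, and that
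\[
\mm(B_s(y))\le(1+\eta)\omega_Ns^N\quad\text{for all }y\in F\cap B_{r/\eta}(x)\text{ and }\eta r\le s\le r/\eta .
\]
Then $N$ is an integer. If the gradient is Hilbertian, $F$ is moreover $\delta$-flat at $(x,r)$.

Indeed, take counterexamples with $\eta\to0$, rescaled so that $r=1$. By Step 1 they form an $(a,1)$-regular sequence. By Step 2 and Proposition \ref{P2}, $N$ is an integer, and in the Hilbertian case a subsequence converges to $\R^N$. This is a contradiction.

\step{Step 4: conclusion} Take $\delta=\delta(N)$ from Proposition \ref{P3} if $N$ is an integer, and $\delta=1$ otherwise. Put $\varepsilon=\eta/2$. The set $E$ is covered by the closed sets
\[
E_i=\{x:\ \mm(B_s(x))\le(1+\eta)\omega_Ns^N\text{ for all }s\le1/i\},\qquad i\in\mathbb N.
\]
On each of them $\mm$ and $\HH^N$ are comparable. Let $F\subset E_i$ be compact, with positive measure. By \eqref{dens}, Step 3 applies at a.e.\ $x\in F$ for all small $r$. This proves (i). In the Hilbertian case, Proposition \ref{P3} shows that $F$ is rectifiable. Exhausting each $E_i$ by compact sets proves (ii). Corollary \ref{cor} follows from the density bound in \cite[2.10.19]{Fe}. \hfill$\square$

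\section{The borderline case: proof of Theorem \ref{T3}}\label{S6}

\step{Step 1: a monotone quantity} Fix $x\in X$. By \eqref{Har}, $\mm(\{x\})=0$. Let $\nu_x$ be the push-forward of $\rho_x^{-N}\mm$ under $\log\rho_x$. For $\eta\in C^1(\R)$ put
\[
\mathcal D(\eta)=\int_\R\big(|\eta'-\kappa\eta|^p-\kappa^p|\eta|^p\big)\,{\rm d}\nu_x .
\]
The integrand vanishes wherever $\eta$ is locally constant. Suppose that $\eta$ vanishes near $+\infty$ and is a multiple of $e^{\kappa t}$ near $-\infty$. Then $u=\rho_x^{-\kappa}\eta(\log\rho_x)$ is admissible in \eqref{Har}, so $\mathcal D(\eta)\ge0$. Define
\[
M(x,t)=\inf\{\mathcal D(\eta):\ \eta=1\text{ on }(-\infty,t],\ \eta=0\text{ near }+\infty\}.
\]
This function is non-decreasing in $t$ and upper semicontinuous in $x$. A fixed cut-off gives $M(x,t)\le C\nu_x([t,t+1])$.

Choose $\chi\in C^1(\R)$ with $0\le\chi'\le\kappa\chi$, such that $\chi=1$ on $[0,\infty)$ and $\chi'=\kappa\chi$ on $(-\infty,-1]$. Then $\chi(t)\ge e^{\kappa t}$ for $t\le0$. If $\eta$ competes for $M(x,t)$, then $\mathcal D(\chi(\cdot-t)\eta)\ge0$. The integrand of this expression is non-positive on $(-\infty,t]$, and it equals $-\kappa^p\chi(\cdot-t)^p$ on $(-\infty,t-1]$. Hence
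\begin{equation}\label{Mlow}
M(x,t)\ge\kappa^pe^{-p\kappa t}\int_{B_{e^{t-1}}(x)}\rho_x^{-p}\,{\rm d}\mm\ge\kappa^pe^{-Nt}\,\mm(B_{e^{t-1}}(x)).
\end{equation}

\step{Step 2: constancy of $M$ gives Euclidean growth} Consider points $x_j$ and numbers $t_j$. Suppose that the translates $\nu_{x_j}(\cdot+t_j)$ converge vaguely to $\nu$, and that $M(x_j,t_j+t)\to M_0$ for every $t$. We claim that
\begin{equation}\label{leb}
\nu=\kappa^{1-p}M_0\,{\rm d}t .
\end{equation}
Let $\zeta\in C^1(\R)$ vanish on $(-\infty,-L]$ and equal a constant $\zeta_+$ on $[L,\infty)$. Put $\eta=1+\tau\zeta$. The product of $\eta(\cdot-t_j)$ with a competitor for $M(x_j,t_j+L)$ competes for $M(x_j,t_j-L)$. Letting $j\to\infty$, we obtain
\[
M_0\le\int\big(|\eta'-\kappa\eta|^p-\kappa^p|\eta|^p\big)\,{\rm d}\nu+|1+\tau\zeta_+|^pM_0
\]
for every $\tau\in\R$, with equality at $\tau=0$. Differentiating there gives
\[
\kappa^{p-1}\int\zeta'\,{\rm d}\nu=M_0\zeta_+=M_0\int\zeta'\,{\rm d}t .
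\]
Since $\zeta'$ is an arbitrary continuous function with compact support, \eqref{leb} follows.

\step{Step 3: proof of {\rm(i)} and {\rm(ii)}} By Step 1, $M_0=\lim_{t\to-\infty}M(x,t)$ exists in $[0,\infty)$, and $r^{-N}\mm(B_r(x))$ is bounded as $r\to0$. By Step 2, the translates $\nu_x(\cdot+t)$ converge vaguely to $\kappa^{1-p}M_0\,{\rm d}t$ as $t\to-\infty$. Therefore
\[
r^{-N}\mm(B_r(x))=\int_{(-\infty,0)}e^{Nt}\,{\rm d}\nu_x(t+\log r)\ \longrightarrow\ \frac{\kappa^{1-p}M_0}N ,
\]
which is (i).

By the theorems of Egorov and Lusin, $\{\Theta>0\}$ is exhausted by compact sets $F$ on which $\Theta$ is continuous and the limit defining it is uniform. Let $x\in F$ satisfy \eqref{dens}, and let $r_j\to0$. The spaces $\big(X,\dd/r_j,\mm/(\Theta(x)r_j^N)\big)$, with $F_j=F$ and $o_j=x$, form a $(1,1)$-regular sequence. They all support \eqref{Har}.

By Proposition \ref{P2}, $N$ is an integer. In the Hilbertian case every limit is $\R^N$, so $F$ is $\delta(N)$-flat at $(x,r)$ for all small $r$. Proposition \ref{P3} then shows that $F$ is rectifiable. Since $\mm$ and $\HH^N$ have the same null subsets of $\{\Theta>0\}$, this proves (ii).

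\step{Step 4: proof of {\rm(iii)}} Now $0\le M\le Cb$ everywhere, and $N$ is an integer by (ii). For $L\ge1$ put
\[
\Delta_L(y,r)=M(y,\log r+L)-M(y,\log r-L),\qquad\bar\Delta_L(x,r)=r^{-N}\int_{B_{Lr}(x)}\Delta_L(y,r)\,{\rm d}\mm(y).
\]
Monotonicity gives $\int_0^\infty\Delta_L(y,r)\,{\rm d}r/r\le2LCb$. By Fubini's theorem, every ball $B$ of radius $R$ satisfies
\[
\int_0^R\int_B\bar\Delta_L(x,r)\,{\rm d}\mm(x)\frac{{\rm d}r}r\le C(L,b)R^N .
\]
So $\{\bar\Delta_L>1/L\}$ is a Carleson set. In view of (C), it remains to find, for each $\delta>0$, an $L$ such that $X$ is $\delta$-flat wherever $\bar\Delta_L\le1/L$.

Suppose that this fails at $(x_j,r_j)$ for $L=j$. Rescale by $r_j$ and pass to a limit $Y$, with $F_j$ the whole space. By Chebyshev's inequality and the lower volume bound, each $y\in Y$ is a limit of points $y_j$ with $\Delta_j(y_j,r_j)\to0$. Step 2, applied along a subsequence with $t_j=\log r_j$, shows that
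\[
\mu(B_s(y))=\theta(y)\,\omega_Ns^N\qquad\text{for all }s>0 .
\]
Letting $s\to\infty$, we see that $\theta$ is constant. After dividing the measures by $\theta$, Proposition \ref{P2} gives $Y=\R^N$, a contradiction. \hfill$\square$

\section{Final comments}\label{S7}

\subsection{On the hypotheses} The model cone shows that the set $E$ in Theorem \ref{T1} cannot be replaced by a single point. In Theorem \ref{T3} positive density is needed, because $\R^n$ supports \eqref{Har} for every real $N\in(p,n]$.

Rectifiability cannot be improved to a manifold structure. The union of two $N$-planes meeting along a line, with its tangential gradient, supports \eqref{Sob} with $\CC=\KK$. This is seen by adding the $p$-th powers of the inequalities on the two planes.

\subsection{Carnot groups} Let $\mathbb G$ be a non-abelian Carnot group of homogeneous dimension $N$. Equip it with a sub-Riemannian distance and with the Haar measure giving mass $\omega_N$ to the unit ball. The horizontal gradient is Hilbertian, and $\mathbb G$ is purely $N$-unrectifiable \cite{Mg}.

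By Theorem \ref{T1}, its Sobolev constant exceeds $(1+\varepsilon)^{1/N}\KK$, with a gap depending only on $N$ and $p$. By Theorem \ref{T3}, its best Hardy constant for the Carnot--Carath\'eodory distance is strictly smaller than $\kappa^p$. For Heisenberg groups and $p=2$, the latter fact is due to Franceschi and Prandi \cite{FP}.

\subsection{Equality at infinity} Suppose that $\mm(B_r(x))/(\omega_Nr^N)\to{\sf AVR}(X)$ as $r\to\infty$, uniformly in $x$. Step 3 of Section \ref{S5}, with $F=X$ and $r$ large, then describes the extremal spaces for \eqref{vol}. If ${\sf AVR}(X)\le(1+\varepsilon)(\KK/\CC)^N$, then $N$ is an integer. If equality holds in \eqref{vol} and the gradient is Hilbertian, every asymptotic cone of $X$ is $\R^N$.

\subsection{What remains open} The conclusions on integer dimension hold for every gradient, and so does rectifiability in Theorem \ref{T2}. We have not removed the Hilbertian assumption from the rectifiability statements in Theorems \ref{T1} and \ref{T3}. Every normed space of dimension $N$ satisfies the hypotheses of Theorem \ref{T2}. The missing step is to decide whether the spaces in Proposition \ref{P2} are always normed spaces.

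\end{document}
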